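# Volterra operators and Carleson measures on Bergman spaces with arbitrary radial weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every radial weight on the unit disc and every $0<p<\infty$, we describe the symbols $g$ for which $T_gf=\int_0^z fg'$ is bounded or compact on the weighted Bergman space $A^p_\omega$. The answer is a local BMO condition determined by the moments of the weight, and it does not depend on $p$. In the same generality we characterize the embeddings $A^p_\omega\subset L^q(\mu)$ for $p\le q$, and the membership of $T_g$ in the Schatten classes. No doubling, smoothness or decay is assumed.

## 1. Introduction

Let $\omega$ be a finite positive Borel measure on $(0,1)$ with $\omega((r,1))>0$ for all $r<1$. The space $A^p_\omega$ consists of the analytic functions on $\mathbb D$ with
$$\|f\|_p^p=\int_0^1M_p^p(r,f)\,d\omega(r)<\infty,\qquad M_p^p(r,f)=\frac1{2\pi}\int_0^{2\pi}|f(re^{i\theta})|^p\,d\theta .$$
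A radial weight $w$ corresponds to $d\omega=2rw(r)\,dr$. We write $f_r(z)=f(rz)$ and
$$T_gf(z)=\int_0^zf(\zeta)g'(\zeta)\,d\zeta,\qquad m(x)=\int_0^1r^x\,d\omega(r)\quad(x\ge0).$$

### The problem and previous results

The problem of describing the $g$ for which $T_g$ is bounded on $A^p_\omega$ goes back to Aleman and Siskakis [4]. The best previous results concern two kinds of weights.

* **Doubling weights.** For the class $\widehat{\mathcal D}$, defined by $\omega((r,1))\le C\omega((\frac{1+r}2,1))$, Peláez and Rättyä described the Carleson measures and the bounded, compact and Schatten class operators $T_g$; see [17, 18, 19].
* **Smooth rapidly decreasing weights.** Dostanić [7] treated exponential weights for $p=2$. Pau and Peláez [16] described the Carleson measures and the bounded, compact and Schatten class $T_g$ for a class $\mathcal W$ of weights with regularity conditions on $\Delta\log w$.

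Recent extensions such as [15, 21] keep hypotheses of these kinds. For a general radial weight, Cascante, Fàbrega, Pascuas and Peláez [6] proved a radicality property of the symbol space and reformulated boundedness as a multiplier problem. They point out that the literature gives no description of the symbol space. To my knowledge, none has appeared since.

### New results

All three theorems hold for every $\omega$ as above. The weight may oscillate, vanish on annuli, decay arbitrarily fast, or be singular.

Define
$$\rho(x)=\inf_{s>0}\Big(\frac{e\,m(x+s)}{m(x)}\Big)^{1/s}.$$
We shall see that $0<\rho(x)<1$ and $\rho(x)\uparrow1$. For a function $h$ on the circle, with mean $h_I$ over an arc $I$, put
$$\|h\|_{*,\delta}=\sup_{|I|\le\delta}\frac1{|I|}\int_I|h-h_I|\,d\theta .$$
Finally, let
$$\beta_g(x)=\|g_{\rho(x)}\|_{*,1/x}\qquad(x\ge1).$$

**Theorem A.** *Let $0<p<\infty$ and let $g$ be analytic in $\mathbb D$. Then $T_g$ is bounded on $A^p_\omega$ if and only if $\beta_g$ is bounded, and*
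$$\|T_g\|_{A^p_\omega\to A^p_\omega}\asymp\sup_{x\ge1}\beta_g(x).$$
*It is compact if and only if $\beta_g(x)\to0$ as $x\to\infty$. In particular, neither property depends on $p$.*

Call a pair $(x,N)$ *flat* if $1\le N\le x$ and $m(x-N)\,m(x+N)\le e^2m(x)^2$. Let $B_a(z)=\sum_n(\bar az)^n/m(2n)$ be the reproducing kernel of $A^2_\omega$.

**Theorem B.** *Let $0<p\le q<\infty$, $\alpha=q/p$, and let $\mu$ be a finite positive Borel measure on $\mathbb D$. With $\sup\emptyset=0$, put*
$$\kappa_\mu(x)=\sup_{N:\ (x,N)\ \mathrm{flat}}\ \sup_\theta\ \Big(\frac N{m(x)}\Big)^{\alpha}\int_{|\arg z-\theta|\le1/N}|z|^{\alpha x}\,d\mu(z).$$
*Then*
$$\|\mathrm{Id}\|^q_{A^p_\omega\to L^q(\mu)}\asymp\mu(\mathbb D)+\sup_{x\ge1}\kappa_\mu(x),$$
*and the embedding is compact if and only if $\kappa_\mu(x)\to0$ as $x\to\infty$.*

*If $p=q$, the embedding is bounded if and only if the Berezin transform $\tilde\mu(a)=B_a(a)^{-1}\int|B_a|^2d\mu$ is bounded. It is compact if and only if $\tilde\mu(a)\to0$ as $|a|\to1$.*

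**Theorem C.** *Let $\sigma_n=e^{-1/n}\big(m(2n+2)/m(2n)\big)^{1/2}$. For $1<p<\infty$,*
$$\|T_g\|^p_{S_p(A^2_\omega)}\asymp\sum_{n\ge1}n^{-p}M_p^p(\sigma_n,g').$$
*For $0<p\le1$, $T_g\in S_p(A^2_\omega)$ if and only if $g$ is constant.*

For orientation, standard weights have $1-\rho(x)\asymp1/x$, and Theorem A gives the Bloch space. The weight $\exp(-(1-r)^{-a})$ has $1-\rho(x)\asymp x^{-1/(1+a)}$, and Theorem A gives the known condition $|g'(z)|\lesssim(1-|z|)^{-1-a}$.

### Method

A norm involving moments also appears in Bellavita, Moreno, Nikolaidis and Peláez [5], who study fractional Volterra operators on $H^p$. They renorm the space using the moments of a radial weight, so that the classical theory of BMOA and Carleson measures applies. Their proof also shows that the renorming inequality holds as soon as it holds for monomials.

Their norm involves both the moments and the tails of the weight, and it is valid exactly for two-sided doubling weights. We prove a general principle of testing on powers (Lemma 1) and use it to renorm $A^p_\omega$ by moments alone (Proposition 2). No doubling is then needed.

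Approximating log-convex functions by sums of powers is an idea of Erdős and Kővári [9]; see also [1]. Attaching radii to blocks of frequencies is in the spirit of Lusky [14] and Harutyunyan and Lusky [11].

### Conventions and classical facts

Implicit constants depend only on $p$, $q$ and $\omega$. Angles are taken modulo $2\pi$. We use the following results.

**(F1)** [8, 10] The function $\log M_p(r,f)$ is nondecreasing and convex in $\log r$. If $F^*(\xi)=\sup\{|F(w)|:|w-\xi|\le2(1-|w|)\}$, then $\|F^*\|_{L^p}\le C_p\|F\|_{H^p}$. Also $|F^{(j)}(w)|\le C_p(1-|w|)^{-j-1/p}\|F\|_{H^p}$ for $j=0,1$.

**(F2)** [2, 3] For $0<p<\infty$ and $h\in\mathrm{BMOA}$, $\|T_hf\|_{H^p}\le C_p\|h\|_{*,2\pi}\|f\|_{H^p}$.

**(F3)** (John–Strömberg [12, 20]) For $0<p<\infty$ and an arc $I_0$,
$$\frac1{|I_0|}\int_{I_0}|h-h_{I_0}|\le C_p\sup_{I\subset I_0}\inf_{c\in\mathbb C}\Big(\frac1{|I|}\int_I|h-c|^p\Big)^{1/p}.$$

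**(F4)** (Carleson–Duren [8, Ch. 9]) Let $\alpha\ge1$, and let $\nu$ be a positive measure on $\{1/2\le|z|<1\}$. Suppose that $\nu\{|z|\ge e^{-\delta},\ |\arg z-\theta|\le\delta\}\le\Lambda\delta^\alpha$ for all $\theta$ and all $\delta>0$. Then Poisson integrals satisfy $\int|P\psi|^{2\alpha}d\nu\le C_\alpha\Lambda\|\psi\|_{L^2}^{2\alpha}$.

Bounded subsets of $A^p_\omega$ are normal families. Hence $T_g$, or the embedding into $L^q(\mu)$, is compact exactly when it sends every bounded sequence tending to $0$ locally uniformly to a sequence tending to $0$ in norm. In that case its norm on the functions vanishing to order at least $n$ at the origin tends to $0$ as $n\to\infty$.

## 2. A norm built from moments

**Lemma 1.** *Let $\nu_1,\nu_2$ be positive measures on $(0,1)$ with $\int r^ud\nu_1\le\int r^ud\nu_2$ for all real $u\ge0$. Then for all analytic $f$ and all $0<p<\infty$,*
$$\int M_p^p(r,f)\,d\nu_1\le18\int M_p^p(r,f)\,d\nu_2 .$$

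*Proof.* Let $f\not\equiv0$. The function $v(s)=\log M_p^p(e^s,f)$ is convex and nondecreasing on $(-\infty,0)$. At each $s$ choose a supporting line $\ell_s\le v$; its slope is nonnegative. The set $E_s=\{v-\ell_s<1\}$ is an open interval containing $s$.

Cover a compact interval $J\subset(-\infty,0)$ by finitely many $E_s$. After redundant intervals are discarded, the cover splits into two families, each consisting of pairwise disjoint intervals.

Let $s_1<s_2<\cdots$ index one family. By disjointness, the affine function $\ell_{s_{j+1}}-\ell_{s_j}$ is at least $1$ at $s_{j+1}$ and at most $-1$ at $s_j$. It is therefore at least $1$ to the right of $s_{j+1}$ and at most $-1$ to the left of $s_j$. Summing two geometric series gives $\sum_je^{\ell_{s_j}}\le2e^v/(1-e^{-1})$ everywhere.

Let $W$ be the sum of the functions $e^{\ell_s}$ over both families. Then $e^v\le eW$ on $J$, and $W\le4e^v/(1-e^{-1})$ everywhere. Since $W(\log r)$ is a positive combination of powers $r^u$ with $u\ge0$,
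$$\int_{\log r\in J}M_p^p(r,f)\,d\nu_1\le e\int W(\log r)\,d\nu_2\le\frac{4e}{1-e^{-1}}\int M_p^p(r,f)\,d\nu_2 .$$
Now let $J$ exhaust $(-\infty,0)$. ∎

### Windows

The function $\varphi=\log m$ is strictly convex on $[0,\infty)$ and smooth on $(0,\infty)$. As $u\to\infty$, we have $\varphi(u)\to-\infty$ and $\varphi(u)/u\to0$, so $\varphi'(u)\uparrow0$. It follows that the infimum
$$\log\rho(x)=\inf_{s>0}\frac{\varphi(x+s)-\varphi(x)+1}s$$
is negative and is attained, say at $x+s=x^\circ$. Moreover $\log\rho(x)=\varphi'(x^\circ)\to0$ as $x\to\infty$. Convexity of $\varphi$ shows that $\rho$ is nondecreasing.

Define $d_x$ by
$$m(u)=m(x)\,\rho(x)^{u-x}\,e^{d_x(u)-1},\qquad u\ge0.\tag{1}$$
Then $d_x$ is strictly convex and nonnegative, with $d_x(x)=1$, $d_x(x^\circ)=0$, and $d_x(u)\to\infty$ as $u\to\infty$. Let $x^+>x^\circ$ be the other solution of $d_x=1$, and put $N(x)=x^+-x$.

On the *window* $[x,x^+]$ we have $0\le d_x\le1$. Outside it, convexity gives $d_x(u)\ge1+\operatorname{dist}(u,[x,x^+])/N(x)$. Hence
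$$|u-x|/N(x)\le d_x(u)+1\qquad(u\ge0).\tag{2}$$

By (1), $m(x^+)=m(x)\rho(x)^{N(x)}$, and therefore
$$d_x(u)-d_{x^+}(u)=(u-x^+)\log\frac{\rho(x^+)}{\rho(x)}.\tag{3}$$
The left side is at most $-1$ at $x^\circ$ and at least $1$ at $(x^+)^\circ$. Thus
$$\log\frac{\rho(x^+)}{\rho(x)}\ge\max\Big(\frac1{N(x)},\frac1{N(x^+)}\Big).\tag{4}$$
In particular $\rho(x)e^{1/N(x)}<1$, and $N(x)\ge1/\log(1/\rho(0))$.

Set $x_0=0$, $x_{k+1}=x_k^+$, and
$$r_k=\rho(x_k),\quad N_k=N(x_k),\quad d_k=d_{x_k},\quad c_k=m(x_k)r_k^{-x_k}=m(x_{k+1})r_k^{-x_{k+1}}.$$
For $k\ge1$ let $\Delta_k=\log(r_k/r_{k-1})$. Then $x_k\to\infty$, $r_k\uparrow1$ and $\Delta_k\to0$. By (4) and $x_k\ge N_{k-1}$,
$$\Delta_kN_k\ge1,\qquad\Delta_kN_{k-1}\ge1,\qquad c_k=e^{-\Delta_kx_k}c_{k-1}\le c_{k-1}/e.\tag{5}$$

For analytic $f$ put
$$a_k(f)=c_kM_p^p(r_k,f),\qquad b_x(f)=\max_{|\log(R/\rho(x))|\le1/(2N(x))}m(x)R^{-x}M_p^p(R,f).$$

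**Proposition 2.** *With absolute constants, $b_x(f)\lesssim\|f\|_p^p$ for all $x\ge0$, and*
$$\|f\|_p^p\asymp\sum_ka_k(f)\asymp\sum_kb_{x_k}(f).$$

*Proof.* If $u\in[x_j,x_{j+1}]$, then $m(u)\le c_jr_j^u$ by (1). Lemma 1 therefore gives
$$\|f\|_p^p\le18\sum_k a_k(f)\le18\sum_k b_{x_k}(f).$$

If $|\log(R/\rho(x))|\le1/(2N(x))$, then (1) and (2) give
$$m(x)R^{u-x}\le e^{3/2}\,m(u)\,e^{-d_x(u)/2}.\tag{6}$$
Lemma 1, applied to a point mass at $R$, gives the bound for $b_x(f)$.

Next, $d_k(u)\ge|k-j|$ for $u\in[x_j,x_{j+1}]$. Indeed, $d_{j\pm1}(u)\ge1$, and (3) and (5) give
$$d_k(u)-d_{k-1}(u)\ge\Delta_kN_{k-1}\ge1\quad(k\ge j+2),$$
$$d_{k-1}(u)-d_k(u)\ge\Delta_kN_k\ge1\quad(1\le k\le j-1).$$
Let $R_k$ attain the maximum in $b_{x_k}(f)$. Summing (6) gives $\sum_km(x_k)R_k^{u-x_k}\le Cm(u)$ for all $u\ge0$. Apply Lemma 1 to the measure with mass $m(x_k)R_k^{-x_k}$ at each $R_k$. ∎

We also need a bound for test functions. Let $0\le A\le B$, and let $Q$ be a polynomial all of whose exponents $n$ satisfy $A\le pn\le B$. Then $M_p^p(t,Q)\le(t^A+t^B)\|Q\|^p_{H^p}$ for all $t>0$. For $t\le1$, this follows by factoring out the lowest power and using monotonicity of means. For $t\ge1$, use the reversed polynomial. Consequently
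$$\|Q(\cdot/r)\|_p^p\le\big(m(A)r^{-A}+m(B)r^{-B}\big)\|Q\|_{H^p}^p\qquad(r>0).\tag{7}$$

In Sections 3 and 4 we write $L=\lceil2/p\rceil$.

## 3. Proof of Theorem A

**Lemma 3.** *Let $f,h$ be analytic near $\overline{\mathbb D}$, let $F=T_hf$, and let $0<\eta\le\delta\le1$. Then*
$$\|F-F_{e^{-\eta}}\|_{H^p}\le C_p\|h\|_{*,\delta}\|f\|_{H^p},\qquad|h'(z)|\le C\|h\|_{*,\delta}\Big(\frac1\delta+\frac1{1-|z|}\Big).$$

*Proof.* Write $\beta=\|h\|_{*,\delta}$. Fix a smooth $\chi\ge0$ with integral $1$ and support in $[-1/4,1/4]$. Put
$$h_2(z)=\int h(ze^{-i\delta t})\chi(t)\,dt,\qquad h_1=h-h_2 .$$
If $|I|=\delta$, then on the middle half of $I$ we have $|h_2-h_I|\le C\beta$ and $|h_2'|\le C\beta/\delta$. Hence $\|h_2'\|_\infty\le C\beta/\delta$, and $|h_1|$ has mean at most $C\beta$ on every arc of length $\delta/2$.

The first of these facts controls the mean oscillation of $h_1$ on arcs of length at most $\delta$. The second controls it on longer arcs. So $\|h_1\|_{*,2\pi}\le C\beta$. Since BMOA embeds in the Bloch space, the bound for $h'$ follows.

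By (F2), $\|T_{h_1}f\|_{H^p}\le C_p\beta\|f\|_{H^p}$. For $|\xi|=1$,
$$|T_{h_2}f(\xi)-T_{h_2}f(e^{-\eta}\xi)|\le\eta\|h_2'\|_\infty f^*(\xi)\le C\beta f^*(\xi).$$
Now apply (F1). ∎

### Sufficiency

Let $F=T_gf$ and $a_k=a_k(f)$. Note that $F_r=T_{g_r}f_r$. Also $\|g_r\|_{*,\delta}$ is nondecreasing in $r$, because for $r<r'$ the function $g_r$ is an average of rotations of $g_{r'}$.

Fix $k$ with $x_k\ge1$. The function $m(x_k)r^{-x_k}M_p^p(r,f)$ is convex in $\log r$. It equals $a_{k-1}$ at $r_{k-1}$ and $a_k$ at $r_k$. Put $t_j=\max(r_ke^{-j/x_k},r_{k-1})$ for $j\ge0$. Whenever $t_j>r_{k-1}$, we obtain
$$c_kM_p^p(t_j,f)\le e^{-j}(a_{k-1}+a_k).$$
Lemma 3 then gives
$$c_k\|F_{t_j}-F_{t_{j+1}}\|_{H^p}^p\lesssim e^{-j}\beta_g(x_k)^p(a_{k-1}+a_k).$$
Let $\gamma=\min(p,1)$, so that $\|\cdot\|_{H^p}^\gamma$ is subadditive. Summing over $j$,
$$E_k:=c_k^{1/p}\|F_{r_k}-F_{r_{k-1}}\|_{H^p}\lesssim\beta_g(x_k)(a_{k-1}+a_k)^{1/p}.$$

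Let $A_k=a_k(F)^{1/p}$. By (5), $A_k^\gamma\le e^{-\gamma/p}A_{k-1}^\gamma+E_k^\gamma$. Fix $K$ with $x_{K+1}\ge1$. Iterating and applying Young's inequality in $\ell^{p/\gamma}$, we get
$$\sum_{k>K}A_k^p\lesssim A_K^p+\sum_{k>K}E_k^p.$$
Also $\sum_{k\le K}A_k^p\lesssim M_p^p(r_K,F)$, since $\sum c_k<\infty$. By Proposition 2,
$$\|T_gf\|_p^p\lesssim\max_{|z|\le r_K}|fg'|^p+\sup_{x\ge x_{K+1}}\beta_g(x)^p\,\|f\|_p^p,\tag{8}$$
with a constant independent of $K$.

For fixed $K$ we have $\max_{|z|\le r_K}|f|\le C_K\|f\|_p$. Lemma 3, applied to $g_{r_{K+1}}$, gives $\max_{|z|\le r_K}|g'|\le C_K\beta_g(x_{K+1})$. Thus $\|T_g\|\lesssim\sup\beta_g$.

Suppose that $\beta_g(x)\to0$. Apply (8) to a bounded sequence tending to $0$ locally uniformly, and then let $K\to\infty$. This shows that $T_g$ is compact.

### Necessity

Fix $x\ge1$ and write $\rho=\rho(x)$, $N=N(x)$, $h=g_\rho$ and $n=\lceil x/p\rceil$. Let $\tau$ be the norm of $T_g$ on the functions vanishing to order at least $n$ at $0$. We show that $\beta_g(x)\lesssim\tau$. This proves necessity for both boundedness and compactness.

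Let $M_0=1+\lfloor N/(pL)\rfloor$, so that $M_0\asymp N$. For $|\zeta|=1$ and an integer $1\le M\le M_0$, put
$$Q(w)=w^n\Big(\frac1M\sum_{j=0}^{M-1}(\bar\zeta w)^j\Big)^L,\qquad f(z)=Q(z/\rho).$$
Since $Lp\ge2$, Parseval's identity gives $\|Q\|_{H^p}^p\le1/M$. Apply (7) with $A=x$ and $B=x+N+p$. Since $m(B)\le m(x+N)=m(x)\rho^N$ and $\rho\ge\rho(0)$, we get
$$\|f\|_p^p\lesssim m(x)\rho^{-x}/M .$$

Let $F=(T_gf)_\rho=T_hQ$. Write $F=w^nG$, and put $\lambda=e^{1/(2N)}$. By Proposition 2,
$$\|F\|_{H^p}^p\le M_p^p(\lambda,G)\le\lambda^{-x}M_p^p(\lambda\rho,T_gf)\le\frac{\rho^x}{m(x)}\,b_x(T_gf)\lesssim\frac{\tau^p}M.\tag{9}$$

*Short arcs.* Take $M=M_0$. Since $1-1/\lambda\asymp1/N$, (9) and (F1) give $|G(\zeta)|\lesssim\tau$ and $|G'(\zeta)|\lesssim N\tau$. As $|Q(\zeta)|=1$,
$$|h'(\zeta)|=|F'(\zeta)|\lesssim(n+N)\tau\lesssim(x+M_0)\tau .$$
This holds for every $\zeta$. So $h$ varies by $O(\tau)$ on each arc of length at most $\min(1/x,1/M_0)$.

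*The remaining arcs.* Let $1/M_0<|I|\le1/x$. Take $\zeta$ to be the midpoint of $I$, and put $M=\lfloor1/|I|\rfloor$ and $a=(1-|I|/2)\zeta$. For $\xi\in I$ and $w$ on the segment $[a,\xi]$,
$$|\arg(\bar\zeta w)|\le|I|/2,\qquad|w|\ge1-|I|/2,\qquad|w-\xi|\le2(1-|w|).$$
Hence $\operatorname{Re}(\bar\zeta w)^j\ge\frac12\cos\frac12$ for $0\le j<M$. Also $|w|^n\gtrsim1$, because $n|I|\le1+1/p$. On the segment we therefore have
$$|Q|\gtrsim1,\qquad|Q'|\le n+LM\lesssim1/|I|.$$
Since $h'=F'/Q$ and $|\xi-a|\le|I|$, integration by parts gives
$$|h(\xi)-h(a)|=\Big|\Big[\frac FQ\Big]_a^\xi+\int_a^\xi\frac{FQ'}{Q^2}\,dw\Big|\lesssim F^*(\xi).$$
By (F1) and (9), $\int_I|h-h(a)|^p\lesssim\tau^p/M\lesssim\tau^p|I|$.

All arcs of length at most $1/x$ are now covered, and (F3) gives $\beta_g(x)\lesssim\tau$. ∎

## 4. Proof of Theorem B

Choose $k_0\ge1$ such that $\Delta_k\le1/2$ for $k\ge k_0$. For such $k$, a *box of generation $k$ and size $\delta$* is a set of one of the following two types.

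* **Outer:** $\{r_ke^{-\delta}\le|z|\le r_k,\ |\arg z-\theta|\le\delta\}$, where $1/N_k\le\delta\le\Delta_k$.
* **Inner:** $\{r_{k-1}\le|z|\le r_{k-1}e^\delta,\ |\arg z-\theta|\le\delta\}$, where $1/N_{k-1}\le\delta\le\Delta_k$.

Put $d\nu_k=(|z|^{x_k}/m(x_k))^\alpha d\mu$. For $K\ge k_0$, let $\Lambda_K$ be the supremum of $\nu_k(S)/\delta^\alpha$ over all boxes $S$ of generation $k\ge K$, where $\delta$ is the size of $S$.

### Step 1. Boxes control the embedding

We prove that, uniformly in $K\ge k_0$,
$$\int_{|z|\ge r_K}|f|^qd\mu\lesssim\Lambda_K\|f\|_p^q.\tag{10}$$

Let $k\ge K$ and $U_k=m(x_k)|z|^{-x_k}|f|^p$. Then $\log U_k$ is subharmonic away from $0$, and $|f|^qd\mu=U_k^\alpha d\nu_k$. Define the collar
$$\mathcal C_k=\{|\log(|z|/r_k)|\le1/(4N_k)\},$$
and let $\mathcal A_k$ be the open annulus between $\mathcal C_{k-1}$ and $\mathcal C_k$.

*The annuli.* On $r_{k-1}<|z|<r_k$, the maximum principle gives $U_k^{1/2}\le P_1+P_2$. Here $P_1$ is the Poisson integral in $\{|z|<r_k\}$ of the boundary values of $U_k^{1/2}$, and $P_2$ is the corresponding Poisson integral in $\{|z|>r_{k-1}\}$. The squared $L^2$ norms of these boundary values are $a_k(f)$ and $a_{k-1}(f)$.

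After the map $z\mapsto z/r_k$, the measure $\nu_k|_{\mathcal A_k}$ satisfies the hypothesis of (F4) with constant $C\Lambda_K$. There are three cases.

* If $\delta<1/(4N_k)$, the set in (F4) misses $\mathcal A_k$.
* If $1/(4N_k)\le\delta\le\Delta_k$, it lies in an outer box of size at most $4\delta$.
* If $\delta>\Delta_k$, its intersection with $\mathcal A_k$ is covered by $O(\delta/\Delta_k)$ boxes of size $\Delta_k$, and $(\delta/\Delta_k)\Delta_k^\alpha\le\delta^\alpha$.

Using inner boxes, the same holds after the map $z\mapsto r_{k-1}/\bar z$. Therefore
$$\int_{\mathcal A_k}|f|^qd\mu\lesssim\Lambda_K\big(a_{k-1}(f)^\alpha+a_k(f)^\alpha\big).$$

*The collars.* Cut $\mathcal C_k$ into $\lceil\pi N_k\rceil$ equal angular pieces $S_j$. Each is covered by an outer box of generation $k$ and an inner box of generation $k+1$, both of size $1/N_k$. On $\{|z|\ge r_k\}$ we have $\nu_k\le\nu_{k+1}$, because $m(x_{k+1})=m(x_k)r_k^{N_k}$. Hence $\nu_k(S_j)\le2\Lambda_KN_k^{-\alpha}$.

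Apply the sub-mean inequality in the variable $\log z$, on discs of radius $1/(4N_k)$. The enlarged pieces have bounded overlap, so
$$\sum_j\sup_{S_j}U_k\lesssim N_k^2\int_{|s|\le1/(2N_k)}\int_0^{2\pi}U_k(r_ke^{s+i\theta})\,d\theta\,ds\lesssim N_k\,b_{x_k}(f).$$
Since $\alpha\ge1$, it follows that $\int_{\mathcal C_k}|f|^qd\mu\lesssim\Lambda_Kb_{x_k}(f)^\alpha$.

Summing over $k$ and using Proposition 2 proves (10).

### Step 2. Sufficiency of the moment condition

Given a box $S$ of generation $k$ and size $\delta$, let $N=1/(2\delta)\ge1$. Put $x=x_k+N$ if $S$ is outer, and $x=x_k-N$ if $S$ is inner.

Then $[x-N,x+N]$ lies in $[x_k,x_{k+1}]$ or in $[x_{k-1},x_k]$, respectively. On that window, $\varphi$ is an affine function plus a function with values in $[0,1]$. So $(x,N)$ is flat.

By (1), $m(x)\le m(x_k)r_k^N$ in the outer case and $m(x)\le m(x_k)r_{k-1}^{-N}$ in the inner case. In both cases
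$$|z|^x/m(x)\ge e^{-1/2}|z|^{x_k}/m(x_k)\qquad(z\in S).$$
Thus $\nu_k(S)\lesssim\kappa_\mu(x)\delta^\alpha$, and
$$\Lambda_K\lesssim\sup\{\kappa_\mu(x):x\ge\max(1,x_{K-1})\}.$$
We also have $\int_{|z|<r_K}|f|^qd\mu\le\mu(\mathbb D)\max_{|z|\le r_K}|f|^q$. Together with (10), taking $K=k_0$ gives the upper norm bound. Letting $K\to\infty$ gives sufficiency for compactness.

### Step 3. Necessity of the moment condition

Testing on $f=1$ bounds $\mu(\mathbb D)$. Let $(x,N)$ be flat, and let $\tau$ be the norm of the embedding on functions vanishing to order at least $\lfloor x/(2p)\rfloor$ at $0$. It suffices to prove
$$\int_{|\arg z-\theta|\le1/N}|z|^{\alpha x}d\mu\lesssim\tau^q\big(m(x)/N\big)^\alpha.\tag{11}$$
Put $n=\lfloor x/p\rfloor$.

If $N<2p(L+1)$, test on $f=z^n$. We have $|f|^p\ge|z|^x$. By log-convexity, $\|f\|_p^p=m(pn)\le m(x)m(0)/m(p)$. This gives (11).

Otherwise let $M=\lfloor(N/(2p)-1)/L\rfloor$, so that $M\ge1$ and $M\asymp N$. Put
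$$D(w)=\frac1{2M+1}\sum_{|j|\le M}w^j,\qquad Q(w)=w^nD(w)^L,\qquad r=\Big(\frac{m(x+N)}{m(x-N)}\Big)^{1/(2N)}.$$
Every exponent $j$ of $Q$ satisfies $|pj-x|\le N/2$. So $Q$ is a polynomial vanishing to order at least $x/(2p)$. Also $\|Q\|_{H^p}^p\le1/(2M+1)$. By flatness,
$$m(x\pm N)r^{-(x\pm N)}=\sqrt{m(x-N)m(x+N)}\;r^{-x}\le e\,m(x)r^{-x}.$$
By (7), the function $f(z)=Q(e^{-i\theta}z/r)$ satisfies $\|f\|_p^p\lesssim m(x)r^{-x}/N$.

For $w\neq0$ with $|\arg w|\le1/M$,
$$\operatorname{Re}D(w)\ge\frac{\cos1}{2M+1}\sum_{j=1}^M\big(|w|^j+|w|^{-j}\big)\ge\frac{\cos1}3\max(1,|w|).$$
Since $pn\le x<pn+p$, we get $|f(z)|^p\gtrsim(|z|/r)^x$ on the whole sector $|\arg z-\theta|\le1/M$. A bounded number of such sectors covers the sector in (11), and (11) follows.

### Step 4. The Berezin transform

Let $\alpha=1$. By Steps 1–3, boundedness and compactness do not depend on $p$, so we may take $p=2$.

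The conditions on $\tilde\mu$ are necessary. Indeed, the normalized kernels have norm $1$, and they tend to $0$ locally uniformly as $|a|\to1$ because $B_a(a)\to\infty$. By (10), sufficiency will follow from
$$\Lambda_K\lesssim\sup_{|a|\ge r_{K-1}}\tilde\mu(a).\tag{12}$$

Let $S$ be an outer box of generation $k$ and size $\delta$. For $R=r_ke^{-\eta}$ with $\delta/4\le\eta\le3\delta/4$, set
$$W(u)=\frac{m(x_k)R^{u-x_k}}{m(u)}=\Big(\frac R{r_k}\Big)^{u-x_k}e^{1-d_k(u)}=\Big(\frac R{r_{k-1}}\Big)^{u-x_k}e^{1-d_{k-1}(u)}.$$
Since $\delta\le\Delta_k$, these formulas give $W(u)\le e^{1-\delta|u-x_k|/4}$ for all $u\ge0$. They also give $W\ge e^{-1}$ on $[x_k,x_k+1/\delta]$, an interval of length at least $2$. Hence
$$\sum_nW(2n)\asymp\delta^{-1},\qquad\sum_n|n-x_k/2|\,W(2n)\lesssim\delta^{-2}.$$
Using $|e^{it}-1|\le|t|$, we conclude that $|\sum_nW(2n)e^{in\vartheta}|\asymp\delta^{-1}$ for $|\vartheta|\le c\delta$, where $c>0$ is absolute.

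Let $|a|=r_ke^{-\delta/2}$, and let $z\in S$ satisfy $|\arg z-\arg a|\le c\delta$. Applying the last estimate with $R=|az|^{1/2}$ and with $R=|a|$ gives
$$\frac{|B_a(z)|^2}{B_a(a)}\asymp\frac{|z|^{x_k}}{\delta\,m(x_k)}.$$
A bounded number of points $a$ accounts for all $z\in S$. Therefore $\nu_k(S)\lesssim\delta\sup_{|a|\ge r_{k-1}}\tilde\mu(a)$.

For an inner box the same argument applies with $R=r_{k-1}e^\eta$, $|a|=r_{k-1}e^{\delta/2}$, and the interval $[x_k-1/\delta,x_k]$. This proves (12). ∎

## 5. Proof of Theorem C

We use three elementary facts about Schatten norms; see [13] for background. The first two hold for $1\le p\le\infty$ and the third for $1\le p<\infty$.

**(i)** For finite sets $Y,Z\subset\mathbb Z$ and $\psi\in L^p(\mathbb T)$,
$$\|(\hat\psi(a-b))_{a\in Y,\,b\in Z}\|_{S_p}\le(|Y||Z|)^{1/(2p)}\|\psi\|_{L^p}.$$
For $p=\infty$ the matrix is a compression of multiplication by $\psi$. For $p=1$ it is an integral against $\psi$ of rank-one matrices of norm $(|Y||Z|)^{1/2}$. Interpolation gives the other cases.

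**(ii)** For real numbers $y_n$, entrywise multiplication by $(e^{-|y_a-y_b|})$ is a contraction on $S_p$. Indeed, $e^{-|y|}=\int e^{ity}\frac{dt}{\pi(1+t^2)}$, so this map is an average of left and right multiplications by diagonal unitaries.

**(iii)** If $(P_k)$ and $(P_k')$ are each sequences of mutually orthogonal projections, then
$$\Big\|\sum_kP_kTP_k'\Big\|_{S_p}^p=\sum_k\|P_kTP_k'\|^p_{S_p}\le\|T\|_{S_p}^p.$$

Let $1\le p<\infty$, with conjugate exponent $p'$. Put $v_n=m(2n)^{1/2}$ and $w_n=v_{n+1}/v_n$. The sequence $w_n$ increases by log-convexity, and $\sigma_n=e^{-1/n}w_n$.

Write $H(z)=zg'(z)=\sum_jH_jz^j$, with $H_j=0$ for $j\le0$. In the orthonormal basis $z^n/v_n$, the matrix of $T_g$ is
$$T_{ab}=\frac{H_{a-b}}a\,\frac{v_a}{v_b}\qquad(a>b\ge0),$$
and its other entries vanish.

Let $Z_{-1}=\{0\}$ and $Z_k=[2^k,2^{k+1})\cap\mathbb Z$ for $k\ge0$. Let $t_{l,k}$ be the $S_p$ norm of the block with rows $Z_l$ and columns $Z_k$. For $k\ge0$ put
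$$s_k=\sigma_{2^k},\qquad u_k=2^{-k/p'}M_p(s_k,H).$$
By monotonicity of $\sigma_n$ and of the integral means,
$$\sum_ku_k^p\asymp\sum_{n\ge1}n^{-p}M_p^p(\sigma_n,g').$$

Let $\Gamma^{(k)}$ be the multiplier in (ii) with $y_n=\log v_n-n\log w_{2^k}$. This sequence is nonincreasing for $n\le2^k$ and nondecreasing afterwards. Thus
$$\Gamma^{(k)}_{ab}=w_{2^k}^{\,b-a}\,\frac{v_a}{v_b}\quad(b<a\le2^k),\qquad\Gamma^{(k)}_{ab}=w_{2^k}^{\,a-b}\,\frac{v_b}{v_a}\quad(2^k\le b<a).$$

**Upper bound.** Let $l\ge0$ and $-1\le k\le l$. For $a\in Z_l$ and $b\in Z_k$,
$$T_{ab}=a^{-1}e^{(a-b)/2^{l+1}}\;\Gamma^{(l+1)}_{ab}\;H_{a-b}\,s_{l+1}^{a-b}.$$
The factor $a^{-1}e^{(a-b)/2^{l+1}}$ amounts to left and right multiplication by diagonal matrices whose norms have product at most $e2^{-l}$. By (i) and (ii),
$$t_{l,k}\lesssim2^{-l}\,2^{(l+k)/(2p)}M_p(s_{l+1},H)\lesssim2^{-(l-k)/(2p)}u_{l+1}.$$
By (iii), the blocks with $l-k=d$ form an operator of $S_p$ norm $O(2^{-d/(2p)}\|u\|_{\ell^p})$. Summing over $d\ge0$ gives $\|T_g\|_{S_p}\lesssim\|u\|_{\ell^p}$.

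**Lower bound.** Fix $k\ge0$ and $\psi$ with $\|\psi\|_{L^{p'}}\le1$. For $b\in Z_k$ and $a\ge2^k$ define
$$X_{ab}=a2^{-k}e^{-(a-b)/2^k}\;\Gamma^{(k)}_{ab}\;\hat\psi(a-b).$$
Then $T_{ab}\overline{X_{ab}}=2^{-k}H_{a-b}s_k^{a-b}\overline{\hat\psi(a-b)}$. Hence, with absolute convergence,
$$\sum_{b\in Z_k}\sum_{a\ge2^k}T_{ab}\overline{X_{ab}}=\frac1{2\pi}\int_0^{2\pi}H(s_ke^{i\theta})\overline{\psi(e^{i\theta})}\,d\theta .$$
By (i) and (ii), the block of $X$ with rows $Z_{k+d}$ has $S_{p'}$ norm at most
$$C\,2^de^{-2^d}\,2^{(2k+d)/(2p')}\le C\,4^de^{-2^d}\,2^{k/p'}.$$
Apply trace duality to each block and take the supremum over $\psi$. This gives
$$u_k\lesssim\sum_{d\ge0}4^de^{-2^d}\,t_{k+d,k}.$$
By (iii), $\sum_kt_{k+d,k}^p\le\|T_g\|_{S_p}^p$ for each $d$. Minkowski's inequality yields $\|u\|_{\ell^p}\lesssim\|T_g\|_{S_p}$.

This proves the theorem for $p>1$. If $T_g\in S_1$, the lower bound gives $\sum_kM_1(s_k,H)<\infty$. The terms are nondecreasing, so $H=0$ and $g$ is constant. Since $S_p\subset S_1$ for $p\le1$, the proof is complete. ∎
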